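\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\bm}{\mathbf m}
\newcommand{\BM}{\mathsf B}

\title{Curvature and Tracy--Widom fluctuations of large balls\\ in highly supercritical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the graph distance in bond percolation on $\Z^2$ with a fixed parameter close to one. Near the axes, we prove that the limit shape is $C^2$ with positive curvature, that distances have Tracy--Widom fluctuations of order $n^{1/3}$, and that they converge to the directed landscape. The proof shows that the directed landscape is stable under renormalization.
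\end{abstract}

\section{Introduction}

Keep each edge of $\Z^2$ independently with probability $p=1-\eps>1/2$. For $a,b\in\R^2$, let $D(a,b)$ be the graph distance between the vertices of the infinite cluster nearest to $a$ and to $b$. By the shape theorem of Garet and Marchand \cite{GM}, $D(0,(n,vn))/n$ converges to a constant $\mu_p(v)$. This is the value at $(1,v)$ of a norm whose unit ball is the limit shape. The shape is flat in the directions of oriented percolation, which begin at slope $\eps+o(\eps)$ \cite{Dur}. For smaller slopes, Basdevant, Enriquez, Gerin and Gou\'er\'e \cite{BEGG}, extending \cite{BEG}, compared distances with the totally asymmetric simple exclusion process (TASEP) and obtained
\begin{equation}\label{e:begg}
\mu_p(\lambda\eps)=1+\eps\,\frac{1+\lambda^2}{2}+O(\eps^2),\qquad |\lambda|\le 1 .
\end{equation}

At a fixed $p$, the error term in \eqref{e:begg} hides both the curvature of the shape and the fluctuations of $D$. The curvature is expected to be positive, and the fluctuations to be those of the Kardar--Parisi--Zhang (KPZ) class. We prove both predictions. Fix $\lambda_0<1$ and put $I_p=[-\lambda_0\eps,\lambda_0\eps]$.

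\begin{theo}\label{t:shape}
There is $p_0<1$ such that, for every $p\in(p_0,1)$, the function $\mu_p$ is $C^2$ on $I_p$ and $\mu_p''>0$ there. Moreover $\eps\mu_p''\to1$ uniformly on $I_p$ as $p\to1$.
\end{theo}

Let $F_2$ be the GUE Tracy--Widom distribution function and $\cL$ the directed landscape \cite{DOV}.

\begin{theo}\label{t:fluct}
For $p\in(p_0,1)$ and $v\in I_p$ there is $\sigma=\sigma_p(v)>0$ such that
\[
\sup_{u\in\R}\Big|\,\P\Big(\frac{n\mu_p(v)-D(0,(n,vn))}{\sigma n^{1/3}}\le u\Big)-F_2(u)\Big|\le C_p\,n^{-c},
\]
where $c>0$ is absolute. All moments converge as well, so the variance of $D(0,(n,vn))$ is asymptotic to a positive multiple of $n^{2/3}$. With $\beta=(2\sigma/\mu_p''(v))^{1/2}$,
\[
\frac{\mu_p(v)(t-s)n+\mu_p'(v)\beta n^{2/3}(y-x)-D\big((sn,vsn+\beta n^{2/3}x),(tn,vtn+\beta n^{2/3}y)\big)}{\sigma n^{1/3}}
\]
converges to $\cL(x,s;y,t)$ in finite-dimensional distributions. As $p\to1$, we have $\sigma_p(\lambda\eps)\sim(\eps/2)^{1/3}(1-\lambda^2)^{2/3}$.
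\end{theo}

In both theorems $p$ does not depend on $n$. We do not treat all $p>1/2$, nor the directions next to the flat edge.

For the graph distance, the best published variance bound known to us is $Cn/\log n$, due to Dembin \cite{Dem}. Auffinger and Damron \cite{AD} proved that first-passage limit shapes are differentiable at the ends of a flat edge. Recently, strict convexity and differentiability were announced for exponential weights \cite{OAI}, and polynomial improvements of the variance bound were proved for rotationally invariant models \cite{BSS,AB}. Two unrefereed manuscripts go further for first-passage percolation. One \cite{BYZ} announces KPZ universality. The other, discussed in \cite{Use}, announces curvature for weights with an exponential moment. We know these two only through papers citing them, have not checked their hypotheses, and do not use them. Here edge lengths take the values $1$ and $\infty$.

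The TASEP serves only to start an induction on scales. Cut a long strip into $M$ slabs. Near the place where a geodesic crosses one slab, the distances to its two ends resemble independent Brownian motions, and the slab acts as an absorbing layer for their sum. We show that four numbers determine the effect of such a layer, up to an error of order $M^{-7/6}$. The landscape has four free parameters, which can be tuned to match these numbers. The $M$ errors then have a small sum, so the model is closer to a landscape at the large scale than at the small one.

Exchanging slabs one at a time is Lindeberg's method, applied to the landscape by Dauvergne and Zhang \cite{DZ2}. Quastel and Sarkar \cite{QS} developed a different comparison with TASEP for exclusion processes. We rely on the Gibbs property of Corwin and Hammond \cite{CH}, and on the description of general profiles by last passage across the Airy line ensemble, used in this way by Sarkar and Vir\'ag \cite{SV}. Section~\ref{s:tasep} treats the first scales. Sections~\ref{s:max} and~\ref{s:layer} analyse one slab, Section~\ref{s:step} performs the change of scale, and Section~\ref{s:end} concludes.

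\section{The connection with TASEP}\label{s:tasep}

\subsection{Comparing two slabs}

A \emph{profile} is a function $\R\to[-\infty,\infty)$ that is bounded above. Its support is the set where it is finite. Profiles and kernels $X(x,y)$ are multiplied in the max-plus sense. For instance $(hX)(y)=\sup_x\{h(x)+X(x,y)\}$ and $hXg=\sup_y\{(hX)(y)+g(y)\}$.

We call $\{\eta\le f\}$ a \emph{no-hit event} for the profile $\eta$, and its complement a hit. An intersection of no-hit events is a no-hit event. Hence the intersection of a no-hit event with $k$ hits is a signed sum of $2^k$ no-hit events.

We consider families of kernels $X=(X_{s,t})$, and write $X_\ell$ for a slab $X_{s,s+\ell}$ of length $\ell$. The \emph{units} of this slab are $\ell^{2/3}$ for space and $\ell^{1/3}$ for heights. Put $Y_{s,t}(x,y)=\cL(x,s;y,t)$. A \emph{landscape} is a family
\[
c_1Y_{c_2s,c_2t}(x,y)+c_3(t-s)+c_4(y-x),\qquad c_1,c_2\in[1/2,2].
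\]
When a landscape serves as reference, we subtract its affine part from all kernels and rescale space and heights by bounded factors, so that it becomes $Y$.

Let $\alpha=1/100$, and let $\theta\gg\theta'\gg\omega$ be small absolute constants, chosen in this order. Define
\[
d_\ell(X,X')=\sup\big|\P(hX_\ell g\le0)-\P(hX'_\ell g\le 0)\big| .
\]
The supremum is over the position of the slab, and over $h,g$ supported in a common interval of length $\ell^{100\omega}$ in its units. We will find a landscape $Y'$ whose distance $d_\ell$ to percolation is at most $\ell^{-\alpha/2}$ for all $\ell$.

Throughout, $N$ is large and $K=N^\omega$. Exponents written $C$ or $c$ are absolute. A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$. We omit negligible terms, and write ``w.o.p.'' for ``outside an event of negligible probability''. The notation $a\lesssim b$ means $a\le N^{C\omega\log^C(1/\omega)}b$ for large $N$. Thus $K^C\lesssim1$, and the loss in $\lesssim$ is smaller than any power of $N$ fixed before $\omega$. We ignore integer parts in lengths of slabs. Finally, we write
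\[
\|\xi\|=\inf\{c:\E e^{|\xi|/c}\le2\},\qquad
\phi_R(u)=\begin{cases}u^2,&|u|\le R,\\ 2R|u|-R^2,&|u|>R.\end{cases}
\]

\subsection{Percolation in a slab}

For columns $s<t$, let $G^{[s,t]}$ be the configuration obtained by opening all edges outside the strip $[s,t]\times\Z$, and all vertical edges of its two boundary columns. Let $D^{[s,t]}(x,y)$ be the distance from $(s,x)$ to $(t,y)$ in $G^{[s,t]}$. Geodesics can be taken inside the strip, and strips with disjoint interiors are independent. Opening edges shortens distances, so
\begin{equation}\label{e:cut}
\min_z\big\{D^{[s,t]}(x,z)+D^{[t,u]}(z,y)\big\}\le D^{[s,u]}(x,y).
\end{equation}

We use the \emph{bypass} of \cite[Proposition 3]{BEGG}. A lattice path whose ends lie in the infinite cluster can be replaced by an open path, at an extra cost of at most $C$ times the total size of the closed dual clusters that it crosses. For a fixed path of length $n$ and small $\eps$, this extra cost $\chi$ satisfies $\E e^{c\chi}\le e^{Cn\eps}$.

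\begin{lem}\label{l:glue}
For small $\eps$ there are variables $\zeta(t,z)$ with $\|\zeta(t,z)\|\le C$ such that
\[
D^{[s,u]}(x,y)\le D^{[s,t]}(x,z)+D^{[t,u]}(z,y)+\zeta(t,z_2)\quad\text{for all }x,y,z,
\]
where $z_2$ is the height at which the second geodesic leaves column $t$ for the last time.
\end{lem}

\begin{proof}
Let $\gamma$ be the first geodesic, stopped when it reaches column $t$, at height $z_1$. By symmetry assume $z_1\le z_2$. Let $z'\ge z_2$ be the lowest height such that $(t,z')$ starts an infinite open path with west and south steps. For fixed $z_2$, the contour argument for oriented percolation \cite{Dur} gives an exponential tail for $z'-z_2$.

Follow this oriented path to column $s$. If it arrives below $x$, it meets $\gamma$. We then follow $\gamma$ to a common point and use the oriented path backwards from there. Otherwise we climb column $s$ from $x$ and use the whole oriented path. Oriented paths are $\ell^1$-geodesics, so in both cases we reach $(t,z')$ in at most $|\gamma|+z'-z_1$ steps. Both $(t,z')$ and $(t,z_2)$ lie in the infinite cluster of $G^{[s,u]}$. We join them by bypassing the vertical segment between them.
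\end{proof}

\subsection{The first scales}

Put rate-one Poisson obstacles on each line $\R\times\{y\}$, $y\in\Z$. Let $d_\Pi(x,s;y,t)$ be the least total variation of an integer-valued path from $x$ at time $s$ to $y$ at time $t$ that avoids them. This is the continuous-time form of the cross model of \cite{BEGG}. It is the height function of TASEP started from a wedge at $x$, in the basic coupling.

For $\lambda_1<1$, $t\ge1$ and $|y|\le\lambda_1t$, the tail bounds for exponential last passage \cite{LR} give
\begin{equation}\label{e:LR}
\big\|d_\Pi(0,0;y,t)-(t^2+y^2)/(2t)\big\|\le C(\lambda_1)\,t^{1/3}.
\end{equation}
In each direction $\lambda\in(-1,1)$, the rescaled kernel converges to the Airy sheet $Y_1$, uniformly on compact sets \cite{ACH}.

Fix $v=\lambda\eps$ and a large $L$. Put $n_0=\lceil L/\eps\rceil$, $\beta_0=(2(1-\lambda^2)L^2)^{1/3}$ and $\sigma_0=\beta_0^2/(2L)$. The \emph{percolation family} is defined, for integers $s<t$, by
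\begin{multline*}
\sigma_0X_{s,t}(x,y)=(t-s)n_0\big(1+\eps\tfrac{1+\lambda^2}2\big)+\lambda\beta_0(y-x)\\
-D^{[sn_0,tn_0]}\big(\lfloor vsn_0+\beta_0x\rfloor,\lfloor vtn_0+\beta_0y\rfloor\big).
\end{multline*}
The same formula defines partial slabs, with ends in $n_0^{-1}\Z$. Let $R_\ell=\ell^{2\omega}$. In the units of $X_\ell$, let $\xi_\ell(R)$ be the least $\xi\ge0$ such that, for all $x$ in a given unit interval,
\[
X_\ell(x,y)\le\xi-\phi_R(y-x)\ \text{ for all }y,\qquad X_\ell(x,y)\ge-\xi-(y-x)^2\ \text{ for }|y-x|\le R.
\]

\begin{lem}\label{l:base}
There is $C=C(\lambda_0)$ with the following property. Given $N_0$, for all small $\eps$ and all $|\lambda|\le\lambda_0$ one can choose $L$, in a finite set independent of $\eps$, so that
\begin{enumerate}[(a)]
\item $d_\ell(X,Y)\le1/N_0$ and $\|\xi_\ell(2R_\ell)\|\le C\log(2\ell)$ for all $\ell\le N_0$;
\item the supremum of $X_{0,t}(x,y)+3|x-y|$ over $t\le1$, $x\in[0,1]$ and $y\in\R$ has positive part of norm at most $C$.
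\end{enumerate}
These bounds also hold for translated and time-reversed slabs.
\end{lem}

\begin{proof}
Consider first $d_\Pi$ in place of the excess of $D^{[s,t]}$ over $t-s$. The bound \eqref{e:LR} remains true, with a larger constant, for the supremum over endpoints in two intervals of length $t^{2/3}$. Indeed, if some pair of endpoints has an unusually small distance, extend it for time $t$ at both ends, to two fixed points. The extensions are independent of the pair and both are typical with probability at least $1/2$, so \eqref{e:LR} applies at time $3t$. For the opposite deviation, join each endpoint to a fixed point through grids of mesh $(2^{-j}t)^{2/3}$ at time distances $2^{-j}t$. A union bound in \eqref{e:LR} shows that level $j$ costs at most $Cj\,2^{-j/3}t^{1/3}$ in norm.

Take $\lambda_1=(3+\lambda_0)/4$. For $|y|>\lambda_1t$, the trivial bound $d_\Pi\ge|y|$ exceeds the tangent to the parabola at $\lambda t$ by $c|y-\lambda t|$. A union bound over intervals now gives the estimate on $\xi_\ell$, for large $L$. The extension argument, applied at the first time a threshold is crossed, gives (b). The bound on $d_\ell$ follows for large $L$ from \cite{ACH} and the anti-concentration bound \eqref{e:anti} below. For fixed $L$ these conclusions persist for nearby $\lambda$, so finitely many values of $L$ suffice.

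Now fix $L$ and let $\eps\to0$. In a strip of bounded height, the closed horizontal edges converge to the obstacles, and consecutive obstacles are separated by a fully open column with probability tending to one. On that event, the excess distances equal $d_\Pi$ for full slabs and are at least $d_\Pi$ for partial ones. It remains to control the far tails. Upward deviations of $X$ are bounded deterministically, because $D^{[s,t]}$ is at least the $\ell^1$ distance. Downward deviations have, by the bypass, a uniform exponential tail beyond a threshold depending only on $L$ and $N_0$. Below these thresholds we use the convergence just described.
\end{proof}

\section{The landscape near a maximum}\label{s:max}

In this section $Y=Y_1$, and $\BM$ is a Brownian motion of variance $2$. We use the invariance of $\cL$ under scaling, translation, shear, reflection and time reversal \cite{DOV}, and the following facts.

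\begin{enumerate}[(L1)]
\item For $x<x'$, the function $Y(x',\cdot)-Y(x,\cdot)$ is nondecreasing. On windows of polynomial size, $|Y(x,y)+(x-y)^2|\le\log^2N$ w.o.p. \cite{DOV}.
\item Let $Y^{(2)}(x,x';y)$ be the passage value of two disjoint paths from $x\le x'$ to $y$ \cite{DZ1}. Let $\Gamma(z,y)=2Y(z,y)-Y^{(2)}(z,z;y)\ge0$ be the gap function studied in \cite{DP}. On polynomial windows and down to polynomially small distances, $Y(x,y)+(x-y)^2$ and $\Gamma$ are w.o.p. $\frac12$-H\"older with constant $\log^2N$. This follows from the two-point bounds of \cite{DZ1}.
\item For fixed $x$ there is a parabolic Airy line ensemble $A=A^x$ with $A_1=Y(x,\cdot)$ and $A_1-A_2=\Gamma(x,\cdot)$ \cite{DZ1}. For $J=[u,v]$, let $\cE_J$ be generated by all of $A$ except $A_1$ inside $J$. Given $\cE_J$, the curve $A_1|_J$ is a Brownian bridge conditioned to stay above $A_2$, and it dominates the free bridge \cite{CH}.
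\item For $x'>x$ put $H_{x'}=Y^{(2)}(x,x';\cdot)-A_1$. Then, for $y\ge u$,
\begin{gather}
Y(x',y)-A_1(y)=\max\Big\{Y(x',u)-A_1(u),\ \sup_{[u,y]}(H_{x'}-A_1)\Big\},\label{e:refl}\\
H_{x'}(y)=Y(x',y)-\min_{z\in[x,x']}\Gamma(z,y).\label{e:gap}
\end{gather}
Both $H_{x'}$ and $Y(x',\cdot)|_{(-\infty,u]}$ are $\cE_J$-measurable. The mirror statements hold for $x'<x$, with the same ensemble.
\item On a fixed compact interval, the increments of $(A_1,A_2)$ have a bounded density with respect to two independent copies of $\BM$ \cite{D1}.
\end{enumerate}

Here is how (L4) follows from the cited work. The two identities are exact for the melon of Brownian last passage, by the isometry \cite[Proposition 4.1]{DOV}, applied in reversed time for \eqref{e:gap}. They pass to the limit by \cite[Theorem 1.2]{DZ1}. In the melon, the two functions are determined by the exterior of the top line on $J$. So in the limit they are conditionally independent of $A_1|_J$ given $\cE_J$. They are also functions of $A$ \cite[Theorem 1.3]{DZ1}, hence $\cE_J$-measurable.

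\subsection{Evolved profiles}

Let $K\le\Lambda\le N$ and $t_0=\Lambda^{-3}$. A profile is \emph{evolved} if it has the form $hY$ or $Yh$, with $h$ independent of $Y$ and supported in $[-\Lambda,\Lambda]$. We look at it on $[-3\Lambda,3\Lambda]$. All the small heights $r$ and $a$ below are at least $N^{-1}$.

\begin{lem}\label{l:dom}
Let $\eta$ be evolved.
\begin{enumerate}[(i)]
\item W.o.p., $|\eta(y)-\eta(y')|\le\log^3N\,(|y-y'|^{1/2}+N^{-10})$ for $|y-y'|\le t_0$, and $\eta(y)\le\eta(\pm\Lambda)-\Lambda$ for $\pm y\ge2\Lambda$.
\item If $E$ depends only on $\eta|_{(-\infty,y]}$, then for any function $f$ on $[0,t_0]$,
\[
\P\big(E,\ \eta(y+\cdot)-\eta(y)\le f\big)\le2\,\P(E)\,\P(\BM\le f).
\]
The mirror statement holds too.
\item $\P(\eta(y)\in I)\le\Lambda^3|I|$ for every interval $I$.
\end{enumerate}
\end{lem}

\begin{proof}
By (L1), the increments of $\eta$ lie between those of $Y(-\Lambda,\cdot)$ and $Y(\Lambda,\cdot)$. This gives (i).

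For (ii), use $A=A^{-\Lambda-1}$ and $J=[y,y+1]$. The event $E$ is in $\cE_J$ by (L4), and the increments of $\eta$ dominate those of $A_1$. These dominate a free bridge, whose slope is $O(\Lambda)$ w.o.p. On $[0,t_0]$ that bridge has density at most $2$ with respect to $\BM$, outside a negligible set.

For (iii), use the ensemble whose top line is $Y(\cdot,y)$. Add to this line $s\le\Lambda^{-2}$ times a trapezoid equal to $1$ on $[-\Lambda,\Lambda]$, with ramps of length one. This preserves the ordering of the lines and raises $\eta(y)$ by $s$. Its Cameron--Martin density is between $1/2$ and $2$ w.o.p. Hence $\P(\eta(y)\in I)\le2\P(\eta(y)\in I+s)$, and we average over $s$.
\end{proof}

\begin{lem}\label{l:few}
Let $\eta$ be evolved.
\begin{enumerate}[(a)]
\item Let $g$ be any profile supported in $[-3\Lambda,3\Lambda]$, and put $\bar g(u)=\sup_{|y-u|\le r^2}g(y)$. Summing over a grid of mesh $r^2\le1$,
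\[
\sum_u\P\big(\eta(u)+\bar g(u)\ge-r,\ \eta+g\le r\big)\le\Lambda^Cr .
\]
In particular,
\begin{equation}\label{e:anti}
\P\big(|\sup(\eta+g)|\le r\big)\le\Lambda^Cr .
\end{equation}
\item Let $g$ be evolved and independent of $\eta$. Let $S=\eta+g$ and $r\le\Lambda^{-C}$. W.o.p., if $S\le r$ everywhere, then $\{S\ge-r\}$ is covered by $s_N:=\lceil\sqrt{\log N}\rceil$ intervals of length $2K^2r^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume $r\le\Lambda^{-C}$. W.o.p., the event at $u$ puts $\eta(u)$ in an interval of length $Kr$, and forces $\eta(y)-\eta(u)+g(y)\le\bar g(u)+Kr$ for all $y$. By Lemma~\ref{l:dom} its probability is at most $\Lambda^Cr\,w_u$, where $w_u$ is the probability that a two-sided $\BM$ satisfies the last inequality for $|y-u|\le t_0$.

Add to $\BM$ a trapezoid of height $K^2r$ on $[u-r^2,u+r^2]$, vanishing at distance $K^6r^2$ from $u$. Its density is again between $1/2$ and $2$ w.o.p. After this shift, the supremum of $\BM+g$ within distance $K^6r^2$ of $u$ exceeds its supremum on the rest of $[u-t_0,u+t_0]$. A given path has this property at no more than $CK^6\Lambda/t_0$ grid points. Hence $\sum_uw_u\le\Lambda^C$.

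(b) Use a grid of mesh $r^2/K$. From left to right, select grid points where $S\ge-2r$, each at distance at least $K^2r^2$ from the previous one. Apply Lemma~\ref{l:dom}(ii) to $\eta$ and then to $g$. After a selection, the probability that $S$ stays below $r$ over the next length $K^2r^2$ is at most $C/K$, given any event on the left. So $s_N$ selections with $S\le r$ have negligible probability.
\end{proof}

\subsection{The Gibbs property near a maximum}

An evolved profile need not be a Brownian bridge on a small interval, because the optimal source may jump there. The next result says that this rarely happens near a maximum.

\begin{prop}\label{p:gibbs}
Let $\eta=hY$ and $g$ be independent evolved profiles, with $h$ finitely supported. Let $J=[u,v]$ have length at most $r^2$. Let $q_J$ be the total variation distance between the Brownian bridge and the law of $\eta|_J$ given $h$ and $\eta|_{J^c}$. Put
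\[
\cN_J=\big\{\eta(u)+\sup\nolimits_Jg\ge-r,\quad \eta+g\le r\text{ outside }J\big\}.
\]
Then $\E[q_J;\cN_J]\le\Lambda^Cr^6$.
\end{prop}

\begin{proof}
Fix $h$, and assume $r\le\Lambda^{-C}$.

\emph{Step 1: a barrier.} For a source $x$ in the support of $h$, use $A=A^x$ and set
\[
b_x=\max_{x'}\{H_{x'}+h(x')-h(x)\},\qquad\text{with }H_x=A_2 .
\]
Let $O_x$ be the event that $x$ strictly beats all sources to its right at $u$, and all sources to its left at $v$. By (L4), $b_x$ and $O_x$ are $\cE_J$-measurable. By \eqref{e:refl} and its mirror, $x$ is the unique optimal source throughout $J$ exactly on
\[
E_x=O_x\cap\{A_1>b_x\text{ on }J\}.
\]
On $E_x$ we have $\eta=h(x)+A_1$ on $J$. Moreover $\eta|_{J^c}$ agrees there with an $\cE_J$-measurable function, since the terms of \eqref{e:refl} coming from $J$ are beaten by the source $x$.

Let $G_x\in\cE_J$ be the event that $O_x$ holds and that $b_x$ lies at least $Kr$ below the chord of $A_1$ over $J$. On $G_x$, given $\cE_J$, the curve $A_1|_J$ is a free bridge and $E_x$ holds, up to a negligible conditional probability. The events $E_x$ are disjoint. With $\mathcal O=\bigcup_x(G_x\cap E_x)$, it follows that
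\[
\E[q_J;\cN_J]\le2\,\P(\mathcal O^c\cap\cN_J).
\]

\emph{Step 2: a small gap.} On $\mathcal O^c$ there are w.o.p. a point $y\in J$ and a source $x$, optimal at $y$, with $A_1^x(y)-b_x(y)\le2Kr$. If some $E_x$ holds, this follows from Lemma~\ref{l:dom}(i). Otherwise take the first point of $J$ at which two sources tie. By \eqref{e:gap} there are a source $x'$, and a point $z$ between $x$ and $x'$, such that
\[
\big[\eta(y)-h(x')-Y(x',y)\big]+\Gamma(z,y)\le2Kr .
\]
Both terms are nonnegative. So $z$ lies between two sources that are optimal at $y$ within $2Kr$. Applying (L1), with one of these sources on each side of $y$, gives
\[
\eta(y')-\eta(y)\ge Y(z,y')-Y(z,y)-2Kr\qquad\text{for all }y'.
\]
By (L2) we may move $y$ to $u$, and $z$ to a grid of mesh $r^2$. Put $r'=K^2r$ and let hats denote increments from $u$. Then $\mathcal O^c\cap\cN_J$ implies w.o.p. that, for some grid point $z$ and $A=A^z$,
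\begin{equation}\label{e:three}
A_1(u)-A_2(u)\le r',\qquad|\eta(u)+g(u)|\le r',\qquad\hat g+\hat A_1\le r'\ \text{ on }[-t_0,t_0].
\end{equation}

\emph{Step 3: the probability of \eqref{e:three}.} Fix $z$. Given $Y$, Lemma~\ref{l:dom} bounds the probability of the last two conditions by $\Lambda^Cr\,\P(\BM+\hat A_1\le r'\mid Y)$, with an independent two-sided $\BM$. The first condition forces $\hat A_2\le\hat A_1+r'$. So we are led to the event
\[
\mathcal I=\{\hat A_2\le\hat A_1+r'\text{ and }\hat A_1\le r'-\BM\text{ on }[-t_0,t_0]\}.
\]
An upward shift of $A_1$, as in Lemma~\ref{l:dom}(iii), does not affect $\mathcal I$. Hence
\[
\P(A_1(u)-A_2(u)\le r',\ \mathcal I)\le\Lambda^Cr\,\P(\mathcal I).
\]
By (L5), we may treat $\hat A_1$ and $\hat A_2$ as independent Brownian motions. Their drift $O(\Lambda)$ costs a bounded factor on $[-t_0,t_0]$. By the Karlin--McGregor formula, three Brownian motions started at spacings $r'$ avoid each other for time $t_0$ with probability at most $C(r'/\sqrt{t_0})^3$. There are two sides, so $\P(\mathcal I)\le\Lambda^Cr^6$.

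Thus \eqref{e:three} has probability at most $\Lambda^Cr^8$. There are $O(\Lambda r^{-2})$ choices of $z$.
\end{proof}

\section{The effect of one slab}\label{s:layer}

\subsection{Admissible families}

Put $\vartheta=N^{-1/7}$. Let $X$ be a family whose slabs over disjoint time intervals are independent. We call it \emph{admissible up to length} $T\le N$ if the following hold for slabs of length $t\le T$. The statements made w.o.p. are uniform over sources in any given interval of length $N^2$.
\begin{enumerate}[(A1)]
\item W.o.p., $|X_{s,u}-X_{s,s'}X_{s',u}|\le K$ for $s<s'<u$ and $|x-y|\le N^2$.
\item W.o.p., $X_t(x,y)\le Kt^{1/3}-(1-K^{-1})\,t\,\phi_\vartheta((y-x)/t)$ for all $y$, and
\[
X_t(x,y)\ge-Kt^{1/3}-(1+K^{-1})(y-x)^2/t\qquad\text{for }|y-x|\le\vartheta t.
\]
\item Every space-time translate of $X_t$ can be coupled with $X_t$ so that they differ by at most $K$.
\item If $t\ge N^{1/2}$ then, in its units, $X_t$ agrees w.o.p. on $\{|x-y|\le K^4\}$ with a kernel whose restrictions to sets of sources at mutual distance at least $K^{10}$ are independent.
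\end{enumerate}
The landscape $Y$ is admissible by \cite[Corollary 10.7]{DOV}. For (A4), restrict to paths that stay within $K^9$ of their source. Their independence comes from last passage approximation, as in the appendix of \cite{D2}. For percolation we have the following result, whose proof is in the Appendix.

\begin{prop}\label{p:tails}
Let $N_0$ be large and let $X$ be as in Lemma~\ref{l:base}. Take as reference a landscape $Y$ whose parameters, in the units of length $N_0$, are within $N_0^{-\alpha/2}$ of the initial ones. Suppose that $d_\ell(X,Y)\le\ell^{-\alpha/2}$ for all $\ell\le T$. Then $\|\xi_\ell(R_\ell)\|\le C\log^8(2\ell)$ for $\ell\le2T$, and $X$ is admissible up to length $\min(2T,N)$ for every $N\ge N_0$. The constants do not depend on $N_0$, $L$ or $\eps$.
\end{prop}

A \emph{word} is a product of at most $N^{1/100}$ consecutive slabs from independent admissible families, with at most ten changes of family. By (A1) and convexity, every portion of a word of length $t\ge N^{1/2}$ satisfies (A2), with $CKt^{1/3}$ in place of $Kt^{1/3}$. A profile is \emph{regular at scale} $\ell$ if, in the units of length $\ell$,
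\[
|\eta(x)-\eta(x')|\le K^3+|x-x'|/4 .
\]

\begin{lem}\label{l:reg}
Let $V$ be a word of length $t$ and let $K\le\Lambda\le N^{1/100}$. Let $h$ be supported in $[-\Lambda,\Lambda]$, in the units of $V$. W.o.p., optimal paths with both ends in $[-\Lambda,\Lambda]$ stay in $[-2\Lambda,2\Lambda]$. Moreover $hV$ and $Vh$ are regular on $[-\Lambda,\Lambda]$ at every scale $\ell$ with $N^{1/2}\le\ell\le t(K^2\Lambda)^{-3}$.
\end{lem}

\begin{proof}
The first claim is immediate from (A2). Consider an optimal path for $(Vh)(x)$, and let $v_s$ be its mean slope over the first $s$ units of time. Applying (A2) to $[0,2s]$ and to its two halves gives
\[
|v_s-v_{2s}|\le CK^{1/2}s^{-1/3}+CK^{-1/2}|v_{2s}| .
\]
Summing over dyadic $s$, we get $|v_s|\le C\Lambda t^{-1/3}+CK^{1/2}s^{-1/3}$ for $s\ge N^{1/2}$. In particular the slopes stay well below $\vartheta$.

For $s\le t\Lambda^{-3}$ and $|x-x'|\le s^{2/3}$, join $x'$ to the optimal path at time $s$. By (A2), this gives $(Vh)(x')\ge(Vh)(x)-CKs^{1/3}$. Longer distances are handled by adding these bounds, and regularity follows. The case of $hV$ is symmetric.
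\end{proof}

We will use this lemma, without further mention, to restrict intermediate profiles to bounded windows.

For fixed profiles put $Z_X(\eta,g)=\P(\eta X_\ell g\le0)$. Work in the units of $X_\ell$, with $\ell\ge N^{1/2}$. Suppose that $\eta$ is regular on an interval of length at most $N$, and that both profiles are supported in this interval. Call $y$ \emph{active} if $\eta(y)+g(y)\ge-2K^3$. By (A2), w.o.p. $X_\ell(x,y)\le2K-|x-y|$ and $X_\ell(y,y)\ge-2K$. We deduce:
\begin{equation}\label{e:local}
\parbox{0.85\textwidth}{If $\sup(\eta+g)>2K$, then $Z_X$ is negligible. Otherwise, w.o.p., every pair with $\eta(x)+X_\ell(x,y)+g(y)>0$ has $y$ active and $|x-y|\le K^4$.}
\end{equation}

\begin{lem}\label{l:wide}
In this situation, let $X,X'$ be admissible, and let $n$ be the number of unit intervals containing an active point. Then $|Z_X-Z_{X'}|\lesssim n\,d_\ell(X,X')$.
\end{lem}

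\begin{proof}
Write $d=d_\ell(X,X')$, and assume $nd\le1$ and $\eta+g\le2K$. Cut space into cells of length $K^{11}$. Let $E_i$ be the event that no target in cell $i$ causes a hit. By \eqref{e:local} and (A4), we may treat the sequence $(E_i)$ as $1$-dependent. Let $p_i$ be the larger of the two probabilities of $E_i^c$. If $\sum p_i\ge K$, the sum is at least $K-1$ for both families, so $Z_X$ and $Z_{X'}$ are negligible. Otherwise some residue class of cells modulo $K^2$ has $\sum p_i\le C/K$. Call these cells separators.

Expand $1_{E_i}=1-1_{E_i^c}$ at each separator. The terms with at least $s_N$ factors $1_{E_i^c}$ contribute at most $(C/K)^{s_N}$, which is negligible. Every other term factorizes over the stretches between separators where the term $1$ was chosen. A stretch has length at most $s_NK^{13}\le\ell^{100\omega}$, and its factor is a signed sum of at most $2^{s_N}$ no-hit probabilities. So its factors for $X$ and $X'$ differ by at most $2^{s_N}d$, and only negligibly if it has no active point.

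Exchange the stretches one at a time. There are at most $Cns_N^2$ possible stretches with an active point. The sum over the choices for all other stretches costs at most $\prod(1+p_i)\le2$, the product being over separators.
\end{proof}

\subsection{Four numbers}

Given continuous profiles, put $S=\eta+g$ and $U=\eta-g$. An \emph{excursion at height} $a$ begins when $S$ rises to $-a$ and ends when it next falls to $-2a$. The excursions are read from left to right. Each is translated so that it starts at time $0$ with $U=0$, and $\tau$ denotes its duration. It is \emph{typical} if
\[
\max S\le a,\qquad\tau\le K^3a^2,\qquad|U_\tau|\le K^2a.
\]
A \emph{weight} at height $a$ is a function $z$ on excursions, with values in $[0,1]$, that vanishes on atypical ones. Let $\Pi_z$ be the product of $z$ over all excursions.

When $\eta$ and $g$ are independent copies of $\BM$, the coordinates $S$ and $U$ are independent Brownian motions of variance $4$. Under this law define
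\[
\bm(z)=\E\big[z\cdot(1,\ U_\tau/a,\ U_\tau^2/a^2,\ \tau/a^2)\big]\in\R^4 .
\]
For two weights, let $\Delta_0$ and $\Delta_1$ be the absolute differences of the first and second coordinates of $\bm$. Let $\Delta_2$ be the sum of those of the last two. Put
\[
\|z-z'\|_a=a\Delta_0+a^2\Delta_1+a^3\Delta_2+a^{7/2}\|z-z'\|_\infty .
\]

\begin{lem}\label{l:coarse}
Let $b=Qa$ with $Q\ge K^C$. To each weight $z$ at height $a$ one can associate a weight $\tilde z$ at height $b$ with the following properties. For a Brownian excursion at height $b$, the weight $\tilde z$ equals the conditional expectation of $\Pi_z$ given $\tau$, $U_\tau$ and $1_{\{\max S\le b\}}$, up to an error $O(e^{-K^c})$ in $L^1$. Moreover
\[
\|\tilde z-\tilde z'\|_\infty\lesssim\|z-z'\|_\infty,\qquad\|\tilde z-\tilde z'\|_b\lesssim\|z-z'\|_a .
\]
\end{lem}

\begin{proof}
Scale so that $b=1$ and $a=1/Q$. Let $\nu$ be the law of $(\tau,U_\tau)$ for a small excursion, weighted by $z$. Its mass is at most $2/3$. Let $\mathsf a,\mathsf b,\mathsf c$ be the sub-probability laws of the times that $S$ takes to go from $-1$ to $-a$, from $-2a$ to $-a$, and from $-2a$ to $-2$, in each case inside $(-2,-a)$. Let $p_t(u)$ be the density of $U_t$. Large excursions containing exactly $n\ge1$ small ones, weighted by $\Pi_z$, give to $(\tau,U_\tau)$ the density
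\[
\Theta_n*\nu^{*n},\qquad\text{where }\Theta_n(t,u)=(\mathsf a*\mathsf b^{*(n-1)}*\mathsf c)(t)\,p_t(u).
\]
The term $n=0$ does not depend on $z$. Unweighted large excursions with $\max S\le1$ have density $f(t)p_t(u)$, where $f$ is the density of the exit time from $(-2,1)$ through $-2$. On typical large excursions with $\tau\ge1/K$, define $\tilde z$ as the sum of the terms $n\le K$, divided by $f(t)p_t(u)$. Elsewhere put $\tilde z=0$. The discarded mass is $O(e^{-K^c})$.

Let $\gamma=2\pi^2/9$. This is the principal eigenvalue for $S$ in $(-2,1)$, and it is below the one for $(-2,-a)$. The explicit exit laws from an interval give, for $j\le2$,
\begin{gather*}
f(t)\ge c\,e^{-1/(8t)-\gamma t},\qquad|\mathsf a^{(j)}(t)|\le C(1+t^{-6})\,e^{-(1-a)^2/(8t)-\gamma t},\\
\int e^{\gamma t}\,\mathsf b(dt)\le1+Ca,\qquad\int e^{\gamma t}\,\mathsf c(dt)\le Ca .
\end{gather*}
For $n\le K$, the measure $\nu^{*n}$ lives on $\{t\le K^4a^2,\ |u|\le K^3a\}$. Take a point $(t,u)$ in the range where $\tilde z$ was defined. Since $Q\ge K^C$, at all points within such a distance of $(t,u)$, the derivatives of $\Theta_n$ of order at most three, and at most two in $t$, are bounded by $K^Ca\,f(t)p_t(u)$.

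Give $u$ degree one and $t$ degree two. The moments of degree $j\le2$ of $\nu^{*n}-\nu'^{*n}$ are $\lesssim a^j\sum_{i\le j}\Delta_i$. Its total variation is at most $n\|z-z'\|_\infty$. Taylor's formula up to degree two therefore yields
\[
\|\tilde z-\tilde z'\|_\infty\lesssim Q^{-1}\Delta_0+Q^{-2}\Delta_1+Q^{-3}\Delta_2+Q^{-4}\|z-z'\|_\infty .
\]
Convolution with $\Theta_n$ does not raise the degree of a polynomial, and the moments of $\Theta_n$ are $O(a)$. So the new moment differences satisfy $\tilde\Delta_j\lesssim\sum_{i\le j}Q^{-i-1}\Delta_i$. These two bounds give the lemma.
\end{proof}

\begin{prop}\label{p:linear}
Let $\eta,g$ be independent profiles, evolved from finitely supported data. For weights $z,z'$ at height $a\le1/2$,
\[
|\E\Pi_z-\E\Pi_{z'}|\lesssim\Lambda^C\|z-z'\|_a .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{l:dom}(i), if $S\le a$ then w.o.p. all excursions lie in $[-2\Lambda,2\Lambda]$. If $a\ge\Lambda^{-C}$, there are w.o.p. at most $\Lambda^{C}$ of them, and the claim follows. Otherwise put $b=a^{11/12}$ and $Q=b/a$. We show that
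\begin{equation}\label{e:up}
\big|\E[\Pi_z-\Pi_{z'}]-\E[\Pi_{\tilde z}-\Pi_{\tilde z'}]\big|\lesssim\Lambda^Cb^4Q^2\|z-z'\|_\infty=\Lambda^Ca^{7/2}\|z-z'\|_\infty .
\end{equation}
The proposition then follows from Lemma~\ref{l:coarse}, after $O(\log(1/\omega))$ iterations.

Take a grid of mesh $b^2$. A grid point is \emph{cold} if $S<-Kb$ there, and \emph{hot} otherwise. A \emph{cluster} is an interval between consecutive cold points that contains a hot point. W.o.p., all excursions at heights $a$ and $b$ lie in clusters, so the four products factorize over clusters. They all vanish unless $S\le b$. In that case Lemma~\ref{l:few}(b) bounds the total length of the clusters by $K^Cb^2$. So the number of excursions is $\lesssim Q^2$.

Replace $(z,z')$ by $(\tilde z,\tilde z')$ cluster by cluster, from left to right. For a grid interval $J$, the corresponding change is
\[
\Phi_J=1_{\{J\text{ is a cluster}\}}\Big(F\big[\Pi_z(J)-\Pi_{\tilde z}(J)\big]-F'\big[\Pi_{z'}(J)-\Pi_{\tilde z'}(J)\big]\Big),
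\]
where $F$ and $F'$ are the products outside $J$. W.o.p. we have $|\Phi_J|\lesssim Q^2\|z-z'\|_\infty$. Also, $\Phi_J$ vanishes unless $S\le r$ outside $J$ and $S\ge-r$ at the left end of $J$, for some $r\lesssim b$. Both facts remain true if $\eta|_J$ or $g|_J$ is replaced by an independent Brownian bridge. By Proposition~\ref{p:gibbs}, applied once to $\eta$ and once to $g$, these replacements change $\E\Phi_J$ by $\lesssim\Lambda^Cb^6Q^2\|z-z'\|_\infty$.

After the replacements, $\E\Phi_J$ is negligible. To see this, condition on the path outside the excursions at height $b$ in $J$, and on the values of $\tau$, $U_\tau$ and $1_{\{\max S\le b\}}$ for each of them. This determines whether $J$ is a cluster, since all points inside such an excursion are hot. The excursions are then independent, with their Brownian conditional laws, and Lemma~\ref{l:coarse} applies. Its error remains negligible, because at the end of each excursion the bridges have density at most $\exp(\log^CN)$ w.o.p.

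There are $\lesssim\Lambda b^{-2}$ possible intervals $J$, and \eqref{e:up} follows.
\end{proof}

\subsection{The weight of a slab}

Let $X$ be admissible and $\ell\ge N^{1/2}$. In the units of $X_\ell$, define a weight $z_X$ at height $K^{10}$ as follows. If an excursion is typical and its two components $\eta,g$ are regular, put $z_X=Z_X(\eta,g)$, with both profiles restricted to the excursion. Otherwise put $z_X=0$. Lemma~\ref{l:wide} gives
\begin{equation}\label{e:zz}
\|z_X-z_{X'}\|_\infty\lesssim d_\ell(X,X').
\end{equation}

Now place the slab between independent evolved profiles, in units where its own height unit is $\rho\le\Lambda^{-C}$. By Lemmas~\ref{l:dom} and~\ref{l:few}, if $S\le K^{10}\rho$, then w.o.p. all excursions are typical and regular. Moreover the active points lie inside them, at distance at least $K^{19}\rho^2$ from their ends. By \eqref{e:local} and (A4), $Z_X$ then factorizes over the excursions. If $S$ exceeds $K^{10}\rho$, both $Z_X$ and $\Pi_{z_X}$ are negligible. Applying (A3) to each factor, we obtain
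\begin{equation}\label{e:link}
\P(\eta X_\ell g\le-\iota)\le\E\Pi_{z_X}\le\P(\eta X_\ell g\le\iota),
\end{equation}
where $\iota$ is the error in (A3). For a landscape, $\iota=0$.

Given a length $B$ and a small $\pi\in\R^4$, define the landscape
\[
Y^\pi_{s,t}(x,y)=(1+\pi_1)Y_{(1+\pi_2)s,(1+\pi_2)t}(x,y)+\pi_3B^{-2/3}(t-s)+\pi_4B^{-1/3}(y-x).
\]

\begin{lem}\label{l:lip}
For $\ell\le B\le N$, we have $d_\ell(Y^\pi,Y^{\pi'})\lesssim|\pi-\pi'|+N^{-1}$.
\end{lem}

\begin{proof}
Changes in $\pi_1,\pi_3,\pi_4$ are handled by (L1) and \eqref{e:anti}. By scaling, it remains to compare $Y_1$ with $Y_{1+e}=Y_{1/2}Y_eY_{1/2}$ for $N^{-1}\le e\le K^{-C}$. By approximation, we may assume that $h$ and $g$ are finitely supported.

Let $z$ be the weight of $Y_e$, at height $a=K^{10}e^{1/3}$. Let $z'$ be the indicator of typical excursions with $\max S\le c'$. Choose $c'\in[-a,a]$ so that $\Delta_0=0$. Both weights are invariant under $U\mapsto-U$, the first by time reversal of $Y$. So $\Delta_1=0$. Proposition~\ref{p:linear} and \eqref{e:link} give
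\[
|\P(hY_{1+e}g\le0)-\P(hY_1g\le c')|\lesssim a^3\lesssim e .
\]
The number $c'$ does not depend on $h$ or $g$. Taking both supported at the origin, and using that $F_2$ has a positive density, we find $|c'|\lesssim e$. Now apply \eqref{e:anti}.
\end{proof}

\section{The change of scale}\label{s:step}

Put $M_*=N^\theta$ and $B=N/M_*$, and let $N^{-\alpha}\le\delta\le N^{-\alpha/2}$. A family is \emph{$\delta$-close} if it is admissible up to length $N$ and
\begin{equation}\label{e:close}
d_\ell(X,Y)\le\delta\,(B/\ell)^{2\alpha}\qquad\text{for }N^{1/2}\le\ell\le B .
\end{equation}
In this section words are made of $\delta$-close families, and we write $\bm(X)=\bm(z_X)$ for the slab $X_B$. All windows and ratios of lengths will be at most $M_*^C$. We take $\theta$ so small that $M_*^C\le N^{\alpha/100}$ for the finitely many exponents $C$ that occur.

Three operations change passage values by at most $N^{1/50}$: cutting slabs by (A1), translating them by (A3), and replacing a profile that enters a landscape slab by a finitely supported one. If the word contains a landscape factor of length at least $N^{1/2}$, then by \eqref{e:anti} this changes no-hit probabilities by at most $N^{-1/10}$. If it does not, we shift the level by that amount, carry out the comparison with a landscape, and apply \eqref{e:anti} at the end. These errors sum to much less than $\delta M_*^{-10}$, and we omit them.

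\subsection{Two rough bounds}

\begin{lem}\label{l:crude}
Let $V$ be a word of length $t\in[B,N]$, and let $h,g$ be supported in $[-\Lambda,\Lambda]$ in its units, with $\Lambda\ge K$. If $\ell\le\min\{B,\,t(K^3\Lambda)^{-3}\}$ and all factors of $V$ have length at least $\ell$, then
\[
|\P(hVg\le0)-\P(hY_tg\le0)|\lesssim\Lambda(t/\ell)^2\delta .
\]
Only admissibility up to length $t$ is needed.
\end{lem}

\begin{proof}
Cut $V$ into slabs of length between $\ell/2$ and $\ell$, and replace them by $Y$ one at a time. At each step, one side of the slab has length at least $t/3$. The profile on that side is regular by Lemma~\ref{l:reg}. Apply Lemma~\ref{l:wide} with $n\le C\Lambda(t/\ell)^{2/3}$, and then \eqref{e:close}.
\end{proof}

In particular, in all our uses, the no-hit probabilities of a profile produced by a word are within
\[
\delta_0:=N^{-\alpha/3}
\]
of those of the profile produced by $Y$.

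\begin{lem}\label{l:slab}
Consider a word of length $T\in[3B,N]$, and profiles supported as in the definition of $d_T$. Changing one factor of length $\ell\le TK^{-C}$ from $X$ to $X'$ changes the no-hit probability by $\lesssim(\ell/T)^{1/3}d_\ell(X,X')$.
\end{lem}

\begin{proof}
Let $\eta$ be the profile on the longer side, which is regular, and condition on the other profile $g$. In the units of the slab, an active point in $[u,u+1]$ forces $\eta(u)+\sup_{[u,u+1]}g\ge-K^4$. By \eqref{e:local} and Lemma~\ref{l:wide}, it suffices to sum over $u$ the probability that this happens while $\eta+g\le K^4$. Each such event is a difference of two no-hit events. So we may replace $\eta$ by an evolved profile, at a total cost $M_*^C\delta_0\le(\ell/T)^{1/3}$. Lemma~\ref{l:few}(a), in the units of the longer side, then bounds the sum by $K^C(\ell/T)^{1/3}$.
\end{proof}

\subsection{Different slabs do not interact}

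Fix profiles $h,g_0$ supported as in the definition of $d_T$. Let $V,V'$ be words whose factors have length at least $B$. Assume that each contains a landscape factor and that $VX_BV'$ has length $T\le N$. Put
\[
\Delta(V,V')=\P(hVX_BV'g_0\le0)-\P(hVY_BV'g_0\le0).
\]
Let $\Delta(Y,Y)$ be the same quantity with $V$ and $V'$ replaced by slabs of $Y$.

\begin{prop}\label{p:decouple}
$|\Delta(V,V')-\Delta(Y,Y)|\lesssim\delta M_*^{-3}$.
\end{prop}

\begin{proof}
By time reversal, it is enough to replace $V$ by $Y$. Cut the middle slab into a first piece of length $G=BM_*^{-10}$, followed by thin slabs of length $\ell=\rho^3G$. Here $\rho=M_*^{-C_1}$, with $C_1$ a large absolute constant. Change these pieces from $X$ to $Y$, from left to right. By Lemma~\ref{l:slab}, the first piece contributes $\lesssim\delta(G/B)^{1/3-2\alpha}\le\delta M_*^{-3}$, whatever $V$ is.

A thin slab contributes $\E\,\Xi(\eta,g)$, where $\Xi=Z_X-Z_Y$. It is preceded by a stretch of $Y$ of length at least $G$. So, in the units of length $G$, the profile $\eta$ is evolved, with $\Lambda\le M_*^8$. Let $\eta'$ be the profile obtained when $V$ is replaced by $Y$. By Lemma~\ref{l:crude}, the no-hit probabilities of $\eta$ and $\eta'$ are within $2\delta_0$. Those of $g$ are within $\delta_0$ of those of an evolved profile $g'$. With $d=d_\ell(X,Y)$, we claim that
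\begin{equation}\label{e:thin}
|\E\,\Xi(\eta,g)-\E\,\Xi(\eta',g)|\lesssim d\,\Lambda^C\big(\rho^4+\rho^{-C}\delta_0^{1/3}\big).
\end{equation}
There are at most $M_*^{10}\rho^{-3}$ thin slabs, and $d\le\delta(M_*^{10}\rho^{-3})^{2\alpha}$. So \eqref{e:thin} proves the proposition, if we choose $C_1$ large and then $\theta$ small.

\emph{Step 1: clusters.} Take a grid of mesh $w=K^{12}\rho^2$ and put $r=K^{10}\rho$. Call a grid point $u$ cold if
\[
\eta(u)+\sup_{|y-u|\le2w}g(y)\le-r,
\]
and hot otherwise. Define clusters as before. By Lemma~\ref{l:dom}(i), w.o.p. no active point lies within $2w$ of a cold point. So $Z_X$ and $Z_Y$ factorize over clusters, by \eqref{e:local} and (A4). Telescoping gives
\begin{equation}\label{e:tele}
\Xi=\sum_{J=[u,v]}1_{\{u,v\text{ cold}\}}\,F_J^-\,\psi_J\,F_J^+ .
\end{equation}
Here $F_J^-$ is $Z_X$ for the profiles restricted to $(-\infty,u]$, and $F_J^+$ is $Z_Y$ for the profiles restricted to $[v,\infty)$. The factor $\psi_J$ is the indicator that all interior grid points are hot, times $Z_X-Z_Y$ for the profiles restricted to $[u+w,v-w]$. We set $\psi_J=0$ if $\eta$ is not regular on that interval.

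Given $g$, the factors $F_J^\pm$ are mixtures of no-hit indicators for $\eta|_{J^c}$. The factor $\psi_J$ depends on $\eta$ only through $[u+w,v-w]$.

\emph{Step 2: long clusters.} If a cluster is longer than $K^4r^2$, then $s_N+1$ equally spaced grid points, at spacing at least $K^3r^2$, are all hot. Consider the event that given points of this kind are hot and $\eta+g\le r$. With $g'$ in place of $g$, it is negligible by Lemma~\ref{l:few}(b). Given $\eta$, it is a signed sum of $2^{s_N+1}$ no-hit events for $g$. So its probability is $\lesssim\delta_0$.

By Lemma~\ref{l:wide}, $\Xi$ and all partial sums in \eqref{e:tele} are $\lesssim d\Lambda^C\rho^{-C}$ w.o.p., and they are negligible unless $\eta+g\le r$. We may therefore keep only intervals of length at most $K^4r^2$. There are $\lesssim\Lambda\rho^{-2}$ of them, and for each one $|\psi_J|\lesssim d$.

\emph{Step 3: resampling.} The term of $J$ is negligible outside the event $\cN_J$ of Proposition~\ref{p:gibbs}, taken with a radius $\lesssim\rho$. This remains so if $\eta|_J$ is replaced by a Brownian bridge. The replacement costs $\lesssim d\,\E[q_J;\cN_J]$. Given $\eta$, the event $\cN_J$ is a difference of two no-hit events for $g$. Comparing with $g'$, we find that the cost is $\lesssim d(\Lambda^C\rho^6+\delta_0)$.

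\emph{Step 4: two real variables.} After resampling, $\psi_J$ is replaced by its bridge average $\bar\psi_J(\eta(u),\eta(v))$. The dependence on the endpoints is only through the Gaussian law of the bridge at $u+w$ and $v-w$. Hence $\bar\psi_J$ is Lipschitz with constant $\lesssim d/\rho$. We may also restrict to $\eta(u)$ and $\eta(v)$ within distance $1$ of $-\sup_Jg$, since the term is negligible otherwise.

Given $g$, cut this square into cells of side at most $\delta_0^{1/3}$, compatible with the two coldness conditions. Approximate $\bar\psi_J$ by a constant on each cell. The indicator of a cell, times a no-hit indicator, is a signed sum of four no-hit indicators. Therefore the expectations for $\eta$ and for $\eta'$ differ by $\lesssim d(\delta_0^{1/3}/\rho+\delta_0\cdot\delta_0^{-2/3})$. Summing over $J$ gives \eqref{e:thin}.
\end{proof}

\subsection{Contraction}

\begin{prop}\label{p:contract}
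Let $X$ and $X'$ be $\delta$-close, with $X'$ a landscape. For $T=MB$ and $1\le M\le M_*$,
\[
d_T(X,X')\lesssim M^{-1/12}\delta+M^2|\bm(X)-\bm(X')| .
\]
\end{prop}

\begin{proof}
For $M\le K^C$ this follows from Lemma~\ref{l:crude}. Otherwise put $\kappa=M^{-c}$, with $c$ small and absolute. Cut the time interval into two end slabs, of length between $\kappa T$ and $2\kappa T$, and at most $M$ blocks of length $B$.

First change the end slabs from $X$ to $X'$. By Lemma~\ref{l:slab}, this costs $\lesssim\kappa^{1/3}\max_{T'}d_{T'}(X,X')$, the maximum being over $T'\in[\kappa T,2\kappa T]$.

Then change the blocks one at a time. Apply Proposition~\ref{p:decouple} to $X$ and to $X'$. Up to an error $\lesssim\delta M_*^{-3}$, each change has the same effect as if the block were surrounded by $Y$. In that case, in the units of length $\kappa T$, the block lies between independent evolved profiles with $\Lambda\lesssim\kappa^{-2/3}$. Its weights are at height $a=K^{10}(\kappa M)^{-1/3}$. By \eqref{e:zz}, \eqref{e:link} and Proposition~\ref{p:linear}, the effect is
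\[
\lesssim\kappa^{-C}\big(M^{-7/6}\delta+|\bm(X)-\bm(X')|\big).
\]
Summing over the blocks and taking $c$ small, we get
\[
d_T(X,X')\lesssim\kappa^{1/3}\max_{T'}d_{T'}(X,X')+M^{-1/12}\delta+M^2|\bm(X)-\bm(X')| .
\]
Since $\kappa^{1/3}(\kappa M)^{-1/12}\le M^{-1/12}$, the claim follows after $O(\log(1/\omega))$ iterations.
\end{proof}

\begin{prop}\label{p:step}
Let $X$ be $\delta$-close, with $\delta=B^{-\alpha}$. There is $\pi$ with $|\pi|\le B^{-0.9\alpha}$ such that
\[
d_\ell(X,Y^\pi)\le N^\alpha\ell^{-2\alpha}\qquad\text{for all }\ell\le N .
\]
\end{prop}

\begin{proof}
Put $M'=N^{\theta'}$ and $R=M'^4\delta$. For $|\pi|\le R$, the landscape $Y^\pi$ is admissible. By Lemma~\ref{l:lip} it is $\delta'$-close for some $\delta'\lesssim R$, and we may take $\delta'\ge\delta$. Let
\[
f(\pi)=\bm(Y^\pi)-\bm(Y).
\]
By Lemma~\ref{l:lip} and \eqref{e:zz}, we can make $f$ continuous by mollifying, at the cost of an error of at most $N^{-1/2}$.

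In the units of length $T$, the variable $Y^\pi_T(0,y)$ has the law of
\[
(1+\pi_1)(1+\pi_2)^{1/3}\chi-\frac{1+\pi_1}{1+\pi_2}\,y^2+(T/B)^{2/3}\pi_3+(T/B)^{1/3}\pi_4\,y,
\]
where $\chi$ has law $F_2$. Taking $T=M'B$ and $y\in\{-1,0,1\}$ shows that $d_T(Y^\pi,Y^{\pi'})\ge c|\pi-\pi'|$. Comparing with Proposition~\ref{p:contract}, we obtain
\[
|f(\pi)-f(\pi')|\ge M'^{-3}R=M'\delta\qquad\text{whenever }|\pi-\pi'|=R .
\]

On the sphere $|\pi|=R$, consider the homotopy
\[
f\Big(\frac{\pi}{1+s}\Big)-f\Big(\frac{-s\pi}{1+s}\Big),\qquad0\le s\le1 .
\]
Its norm is always at least $M'\delta$. At $s=1$ it is odd, so it has odd degree by Borsuk's theorem. Hence the image of the ball $|\pi|\le R$ under $f$ contains the ball of radius $M'\delta/2$. By \eqref{e:zz}, $|\bm(X)-\bm(Y)|\lesssim\delta$. So there is $|\pi|\le R$ with $|\bm(X)-\bm(Y^\pi)|\le2N^{-1/2}$.

For $\ell\in[B,N]$, Proposition~\ref{p:contract} now gives $d_\ell(X,Y^\pi)\lesssim(B/\ell)^{1/12}R$. For $\ell\in[N^{1/2},B]$, \eqref{e:close} and Lemma~\ref{l:lip} give $d_\ell(X,Y^\pi)\lesssim(B/\ell)^{2\alpha}R$. If $5\theta'<\alpha\theta$, both bounds are at most $M_*^\alpha\delta(B/\ell)^{2\alpha}=N^\alpha\ell^{-2\alpha}$. For $\ell\le N^{1/2}$ there is nothing to prove.
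\end{proof}

\section{Back to percolation}\label{s:end}

\begin{proof}[Proof of Theorems~\ref{t:shape} and~\ref{t:fluct}]
Enlarge $\lambda_0$ slightly. Fix a large $N_0$, and let $X$ be the percolation family of Lemma~\ref{l:base}.

\emph{The induction.} Put $B_0=N_0$ and $B_{k+1}=B_k^{1/(1-\theta)}$. We construct landscapes $Y^{(k)}$, starting from $Y^{(0)}=Y$, such that
\begin{equation}\label{e:ind}
d_\ell(X,Y^{(k)})\le B_k^\alpha\ell^{-2\alpha}\qquad\text{for }\ell\le B_k .
\end{equation}
We also require that the parameters of $Y^{(k+1)}$ differ from those of $Y^{(k)}$ by at most $B_k^{-0.9\alpha}$, in the units of length $B_k$.

Suppose this is done up to step $k$. By Lemma~\ref{l:lip}, the change made at step $j$ moves $d_\ell$ by at most $B_j^{-0.8\alpha}$, for every $\ell\le B_j$. Use \eqref{e:ind} at the first step $j$ with $B_j\ge\ell$, or Lemma~\ref{l:base} if $\ell\le N_0$, and add the later changes. This gives
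\begin{equation}\label{e:all}
d_\ell(X,Y^{(k)})\le\ell^{-\alpha/2}\qquad\text{for }\ell\le B_k .
\end{equation}

Take $Y^{(k)}$ as reference, with $B=B_k$ and $N=B_{k+1}$. If the bound in \eqref{e:all} holds up to some $T\in[B,N]$, then $X$ is admissible up to $\min(2T,N)$ by Proposition~\ref{p:tails}. Lemma~\ref{l:crude} then extends the bound to that length. By repeated doubling, $X$ is admissible up to $N$, hence $B^{-\alpha}$-close. Proposition~\ref{p:step} provides $Y^{(k+1)}$.

The parameters converge to those of a landscape $Y^\infty$, and
\begin{equation}\label{e:final}
d_\ell(X,Y^\infty)\le\ell^{-\alpha/2}\qquad\text{for all }\ell .
\end{equation}
They differ from the initial parameters by $o(1)$ as $N_0\to\infty$.

\emph{Removing the open boundary columns.} Take two points at horizontal distance of order $n$, within $n^{0.7}$ of a line of slope $v$. We claim that their slab distance and their distance $D$ differ by at most $\log^Cn$, outside an event of probability $O(n^{-k})$ for every $k$. One inequality follows from monotonicity and the bypass.

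For the other, apply the construction of Lemma~\ref{l:glue} at the right end of a slab geodesic. If the oriented path missed the geodesic, the slab distance would be within $\log^Cn$ of the $\ell^1$ distance. This is excluded by (A2), since $(1+\lambda^2)/2>|\lambda|$. So the final vertical segment can be replaced by open edges. We then do the same at the left end. Moving an endpoint by a bounded distance also costs at most $\log^Cn$, so $n$ need not be a multiple of $n_0$.

\emph{One-point laws and curvature.} Apply \eqref{e:final} to profiles supported at single points. There are constants $m_0,m_1$ and $m_2,\sigma>0$, depending on $v$, such that
\begin{equation}\label{e:one}
\frac{n(m_0+m_1u+m_2u^2)-D(0,(n,(v+u)n))}{\sigma n^{1/3}}
\end{equation}
is within $C_pn^{-c}$ of $F_2$ in Kolmogorov distance, uniformly for $|u|\le c_pn^{-1/3+100\omega}$. Taking $u=0$ identifies $m_0=\mu_p(v)$ and proves the first assertion of Theorem~\ref{t:fluct}. By Proposition~\ref{p:tails} and the bypass, every moment of \eqref{e:one} is bounded by a power of $\log n$. Together with the polynomial rate, this gives convergence of moments.

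For fixed $p$, these estimates are uniform in $v$. Compare \eqref{e:one} with the estimate centred at the direction $v+u$. This gives
\[
|\mu_p(v+u)-\mu_p(v)-m_1u-m_2u^2|\le C_pn^{-2/3}\qquad\text{for }|u|\le c_pn^{-1/3+100\omega}.
\]
Choosing $n$ as large as possible makes the right side $O(|u|^{2+\omega})$. Comparing these expansions at $v$ and at $v+u$ shows that $m_2$ is continuous and that $m_1'=2m_2$. So $\mu_p$ is $C^2$, with $\mu_p'=m_1$ and $\mu_p''=2m_2>0$.

The initial parameters correspond to $m_2=1/(2\eps)$ and $\sigma=(\eps/2)^{1/3}(1-\lambda^2)^{2/3}$, up to factors tending to one as $\eps\to0$. Since $N_0$ can be taken arbitrarily large as $\eps\to0$, the two asymptotic statements follow.

\emph{The landscape.} We use the characterization of Dauvergne and Zhang \cite[Theorem 1.3]{DZ2}. It concerns random operators $\mathcal K_{s,t}$, at rational times, acting on profiles with finite rational support and rational values. Suppose that each $\mathcal K_{s,t}h$ has the law of $hY_{s,t}$, that operators over disjoint intervals are independent, that they commute with adding constants, and that $g\le\mathcal K_{s,s'}h$ implies $\mathcal K_{s',t}g\le\mathcal K_{s,t}h$. Then $\mathcal K_{s,t}h=hY_{s,t}$ for a single directed landscape. The rationals may be replaced by any countable dense set.

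The rescaled distances in Theorem~\ref{t:fluct} are tight at each point. Let $\mathcal M$ be a subsequential limit on such a countable set, and put $\mathcal K_{s,t}h=h\mathcal M_{s,t}$. By \eqref{e:final}, this has the law of $hY_{s,t}$ on that set, and so it extends continuously. Independence is inherited from the slabs, and the last condition follows from the triangle inequality for $D$. Hence $\mathcal M$ is the directed landscape.
\end{proof}

\section*{Appendix: Proof of Proposition~\ref{p:tails}}

\emph{The bound on $\xi_\ell$.} Let $b_\ell$ be the supremum of $\|\xi_\ell(R_\ell)\|$ over translates. For $\ell\le N_0$, Lemma~\ref{l:base} gives $b_\ell\le C\log(2\ell)$. The change of reference is absorbed by passing from $2R_\ell$ to $R_\ell$.

For $t\in(N_0,2T]$ we argue by induction. Cut the slab into $m=\lceil\log^9t\rceil$ slabs $X^{(i)}$ of length $\ell$, and work in their units. Put $R=R_\ell$, $R'=R_tm^{-1/3}\le R/4$ and $\chi=\phi_R-\phi_{R'}$. Then $\chi\ge0$, and $\chi(u)\ge|u|$ for $|u|\ge R$. Define
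\[
\xi^{(i)}=\sup_{x,y}\Big[X^{(i)}(x,y)+\phi_{R'}(y-x)+\tfrac12\chi(y-x)-\frac{(|x|-2mR)_+}{4m^2}\Big]_+ .
\]
A path from $[0,m^{2/3}]$ that reaches a distance $J>2mR$ has a step of size at least $J/(2m)$. So its terms $\chi/2$ pay for all the penalties. By \eqref{e:cut} and convexity, the upper deviation of $X_t$, in its own units, is at most $m^{-1/3}\sum_i\xi^{(i)}$.

A union bound over unit intervals gives $\|\xi^{(i)}\|\le Cb_\ell\log t$. We also claim that $\xi^{(i)}\le\log^2t$ with probability at least $1-\ell^{-\alpha/4}$. For $|x|\ge R^2$ or $|y-x|\ge R$, this follows from the induction hypothesis, since $R$ is much larger than $m^2b_\ell\log^2t$. The remaining region is covered by $CR^3$ pairs of unit intervals. On each pair, $(y-x)^2$ is a function of $x$ plus a function of $y$, up to $O(1)$. So the bound on $d_\ell$ and (L1) apply. It follows that $\E\xi^{(i)}\le C\log^2t$.

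For independent nonnegative variables, \cite[Theorem 6.21]{LT} gives
\[
\Big\|\sum_i\xi^{(i)}\Big\|\le C\Big(\sum_i\E\xi^{(i)}+\big\|\max_i\xi^{(i)}\big\|\Big).
\]

For the lower deviation, route the path through the integer points nearest to the straight line. The first and last slabs are controlled by $b_\ell$. For each other slab, take the largest deviation over the at most $CR^2m^2$ relevant pairs of integer points. These variables are independent, and they satisfy the same two bounds as $\xi^{(i)}$. Each junction is repaired by Lemma~\ref{l:glue}. The height $z_2$ there differs from the next routing point by at most the excess length of that geodesic, so a union bound shows that the repair has norm $O(\log t)$. Altogether,
\[
b_t\le Cm^{2/3}\log^2t+Cm^{-1/3}\log^2t\cdot b_\ell .
\]
This closes the induction, with $b_t\le C\log^8t$.

\emph{Admissibility.} Property (A1) follows from \eqref{e:cut} and Lemma~\ref{l:glue}. Property (A3) holds because slab distances are $1$-Lipschitz in each endpoint.

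W.o.p., all the variables $\xi_\ell(R_\ell)$ in a polynomial window are at most $k=\log^{11}N$. This gives (A2) directly when $\vartheta t^{1/3}\le R_t$. Otherwise $t\ge N^{3/7}$. For a slope $u$, put $\bar u=\min(|u|,\vartheta)$, and cut the slab into pieces of length $\ell=\min(t,K^2\bar u^{-3})$. Then $R_\ell\ge K^{2/3}\ge\bar u\,\ell^{1/3}$. We add the bounds for the pieces, using convexity for the upper bound and the straight line for the lower bound. The total error is at most
\[
Ckt\ell^{-2/3}\le Kt^{1/3}+t\bar u^2/K,
\]
which is (A2).

Finally, work in the units of a slab of length $t\ge N^{1/2}$, and let $|x-y|\le K^4$. Suppose that a geodesic visits height $z$ in some column $t'$. By monotonicity, $X_t(x,y)\le X_{0,t'}(x,z)+X_{t',t}(z,y)$. By (A2), \eqref{e:cut} and Lemma~\ref{l:base}(b), the right side is w.o.p. at most $CK-|z-x|$. The left side is at least $-CK^8$. So geodesics stay within $K^9$ of their source. The kernel restricted to such paths has the independence required in (A4). \qed

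\end{document}
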